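# Extended states and positive conductivity for random band matrices of fixed bandwidth in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random band matrices in dimension $d\ge3$ are conjectured to be delocalized once the bandwidth exceeds a constant, however large the system. Previous results require the bandwidth to grow with the volume. We prove that the Gaussian block band matrix on $\mathbb Z^d$ with a large fixed bandwidth has purely absolutely continuous spectrum in the bulk. We also prove that its conductivity is positive, so that transport is at least diffusive at all large times.

## 1. Introduction

### 1.1 The result

Fix $d\ge3$ and $0<\tau<1/(2d)$. For $a,b\in\mathbb Z^d$ put $S_{aa}=1-2d\tau$, $S_{ab}=\tau$ for nearest neighbours $a\sim b$, and $S_{ab}=0$ otherwise. Let $H$ be the Hermitian operator on $\ell^2(\mathbb Z^d;\mathbb C^n)$ whose block $H_{ab}$ has centred complex Gaussian entries of variance $S_{ab}/n$. The entries are independent up to symmetry and real on the diagonal. They grow at most logarithmically, so $H$ is almost surely essentially self-adjoint on finitely supported vectors.

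This is Wegner's $n$-orbital model. With $n=W^d$ it is the band matrix of bandwidth $W$ studied in [DYYY], and in [LY] for $d=2$.

For a matrix $X$ write $\langle X\rangle=n^{-1}\operatorname{Tr}X$ and $|X|=\langle X^*X\rangle^{1/2}$. Let $\mathcal G=(H-E-i\eta)^{-1}$.

**Theorem.** Let $0<\kappa<2$ and $I=[-2+\kappa,2-\kappa]$. There are $n_0$ and $c>0$, depending only on $d,\tau,\kappa$, such that the following hold for every $n\ge n_0$.

**(i)** Almost surely, the spectral measure of every basis vector is equivalent to Lebesgue measure on $I$. In particular, $I\subset\sigma(H)$ and the spectrum in $I$ is purely absolutely continuous.

**(ii)** For all $E\in I$ and all $0<\eta\le1/n$,
$$\mathbb P\big(\operatorname{Im}\langle\mathcal G_{00}\rangle\ge c\big)\ge\tfrac12,\qquad \eta\sum_{|b|\ge c\eta^{-1/2}}\mathbb E|\mathcal G_{0b}|^2\ge c .$$

The theorem has three immediate consequences.

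1. **Transport.** The Kubo expression $\eta^2\sum_b|b|^2\,\mathbb E|\mathcal G_{0b}|^2$ stays above $c^3$ as $\eta\downarrow0$. By Plancherel's identity, for every $t_0\ge n$,
$$\frac2{t_0}\int_0^\infty e^{-2t/t_0}\sum_b|b|^2\,\mathbb E\big|(e^{-itH})_{0b}\big|^2dt\ \ge\ c't_0 .$$
2. **Finite volume.** On a torus with $N$ orbitals and $n\ge n_0$ fixed, the normalized eigenvectors satisfy $\mathbb E\,N^{-1}\sum_{\lambda_k\in I}\|\psi_k\|_4^4\to0$ as $N\to\infty$. Indeed, the spectral measures converge weakly to measures with no atoms in $I$.
3. **Two phases.** For $\tau\le c/n$, fractional moments of the resolvent decay exponentially [PSSS, Theorem 1]. So at each fixed large $n$ the model has both an insulating and a metallic phase.

### 1.2 Previous results

The band matrix conjecture predicts critical bandwidths $\sqrt N$, $\sqrt{\log N}$ and $O(1)$ for $d=1$, $d=2$ and $d\ge3$; see [DYYY, LY]. For $d\ge3$ it is stated in terms of absolutely continuous spectrum in [PSSS].

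Yau and Yin [YY] proved delocalization with the optimal exponent for $d=1$. For $d\ge3$, the best result is due to Dubova, Yang, Yau and Yin [DYYY] and requires $W\ge N^\varepsilon$. Lai and Yang [LY] reached $W\ge(\log N)^{1+\varepsilon}$ for $d=2$ and expect a polylogarithmic condition for $d\ge3$. They also showed that the uniform entrywise local law fails in $d=2$ below logarithmic bandwidth. At fixed coupling, a quasi-diffusive phase was proved for a supersymmetric toy model in [DSZ].

A recent preprint of OpenAI [OAI] claims an interval of purely absolutely continuous spectrum for the scalar Anderson model at weak disorder in $d\ge3$. We know it only through the accounts in [JL26, LY] and use nothing from it. According to [LY], a quantitative description of those extended states remains open.

The new points here are that the bandwidth is independent of the volume, that the whole bulk is covered, and that the transport bound holds for arbitrarily long times. We do not prove a matching upper bound on transport, and the proof does not apply to $d=2$.

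### 1.3 Method

We reveal the diagonal disorder gradually. Variance $R$ that is still hidden at a site $a$ is replaced by the complex potential $-R\langle G_{aa}\rangle$, which makes the resolvent $G$ nearly a martingale. Ward's identity turns the numbers $|G_{ab}|^2$ into the conductances of an electrical network. Revealing more disorder adds resistors in series, up to an error of relative size $R^c$ in the sense of quadratic forms. For $d\ge3$, Sobolev's inequality closes the estimates and the errors are summable over scales.

At fixed $n$ these estimates fail at a positive density of places. There we substitute artificial noise, so that an auxiliary operator satisfies them everywhere. Many scales later we restore the true noise. The danger is then a resonance, and Lemma 5.1 shows that its probability is smaller than any power of $R$.

The flow comes from [SW, YY]. Dirichlet form bounds on its noise appear in [LY, Section 5], and $\ell^p$ resolvent bounds in [BDH]. The network comparison is inspired by randomized Gaussian elimination [KS]. We also use ideas of Beck [Be], Minami [Mi], Fröhlich and Spencer [FS], and Jakšić and Last [JL00].

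### 1.4 Conventions

Constants $c,C$ depend only on $d,\tau,\kappa$, and $n$ is large. Fix $z=E+i\eta$ as in (ii). Let $m$ solve $1+zm+m^2=0$ with $\operatorname{Im}m>0$. Until the end of Section 8.1 we work on $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ with the sup distance, where $L$ is a power of two that is large in terms of $n$ and $\eta$.

A *scale* is a power $R$ of $1/2$ with $R\le n^{-1/(100d)}$. The largest scale is $R_0$. Put
$$r=R^{-4},\qquad \epsilon_0=n^{-1/4}R^{1/20},\qquad\gamma=10^{-3},\qquad\alpha=\frac{\gamma}{3(d+3)} .$$
An event holds *with overwhelming probability* (w.o.p.) if, for each fixed $k$, its probability is at least $1-R^k$ once $n$ is large, uniformly in all other data. We write $X\prec Y$ if $|X|\le R^{-\varepsilon}Y$ w.o.p. for each fixed $\varepsilon>0$.

$\mathrm{GUE}(s)$ denotes the $n\times n$ ensemble with entry variance $s/n$. We have $\|X\|\le\sqrt n|X|$, and for $\xi\sim\mathrm{GUE}(1)$,
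$$\mathbb E\,\xi X\xi=\langle X\rangle,\qquad \mathbb E|\langle\xi XY\rangle|^2\le n^{-1}|X|^2|Y|^2. \tag{1.1}$$

We use two quoted inequalities.

**Matrix Freedman inequality** [Tr, BGM]. Let $M_t$ be a continuous $k_1\times k_2$ matrix martingale with $M_0=0$. Let $v_t$ be the larger of the norms of $\int_0^t dM\,dM^*$ and $\int_0^t dM^*dM$. Then
$$\mathbb P(\exists t:\|M_t\|\ge x,\ v_t\le v)\le(k_1+k_2)e^{-x^2/2v}.$$
If $k_1,k_2,v_t\le R^{-C}$, a union bound over dyadic $v$ gives $\sup_{u\le t}\|M_u\|\prec\sqrt{v_t}+R^k$ for every fixed $k$.

**Wegner estimate** [PSSS, Theorem 2]. On $\mathbb T$, the expected number of eigenvalues of $H$ in an interval $J$ is at most $Cn|\mathbb T||J|$.

We discard the null event that some principal minor of $H-E$ vanishes.

## 2. Configurations

Let $A\subset\mathbb T$ be a set of *live* sites; the others are *dead*. An edge is live if both its ends are. A *dead cluster* is a connected component of the graph formed by the edges that are not live.

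A *configuration at scale $R$* consists of $A$, a Hermitian nearest-neighbour block matrix $K$, and complex numbers $Z_a$, subject to three conditions.

- **(C1)** $\|K_{ab}\|\le3$ on live edges, and $K_{ab}=H_{ab}$ when $a,b$ are both dead.
- **(C2)** $Z_a=E$ at dead sites, and $y_a:=\operatorname{Im}Z_a\in[\frac1{10}R\operatorname{Im}m,\,5R]$ at live sites.
- **(C3)** Every dead cluster has at most $1/R$ sites.

The matrix $K-Z$ is invertible, because a null vector would vanish on $A$ and so be a null vector of a principal submatrix of $H-E$. Let $G$ be the restriction of $(K-Z)^{-1}$ to $A\times A$. Define
$$g_a=\langle G_{aa}\rangle,\quad\rho_a=\operatorname{Im}g_a,\quad T_{ab}=|G_{ab}|^2,\quad T^+_{ab}=\langle G_{ab}G_{ba}\rangle,$$
$$F=y^{1/2}Gy^{1/2},\qquad c_{ab}=|F_{ab}|^2=y_ay_bT_{ab},\qquad\pi_a=y_a\rho_a .$$
Ward's identity $\operatorname{Im}G=GyG^*=G^*yG$ says that $\mathcal S=1+2iF$ is unitary. Hence
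$$\|F\|\le1,\qquad\|G\|\le C/R,\qquad\sum_bc_{ab}=\sum_bc_{ba}=\pi_a. \tag{2.1}$$

### 2.1 Locality

The *hull* of a set is its union with all dead clusters that meet it. Every edge leaving a hull $U$ is live. We write $\partial U$ for the set of both endpoints of these edges. A kernel is *negligible* if it is bounded by $R^{-C}\exp(-R^{-1}-R^3|a-b|)$.

**Lemma 2.1.** We have $\|G_{ab}\|\le CR^{-1}e^{-cR^2|a-b|}$. If two configurations agree within distance $r$ of a live site $a$, their resolvents differ negligibly in row $a$ and column $a$.

*Proof.* Let $\psi=(K-Z)^{-1}v$, with $v$ a unit vector supported at $a$. If $U$ is a hull not containing $a$, the identity $\operatorname{Im}(1_U\psi,(K-Z)\psi)=0$ gives
$$\sum_{b\in U\cap A}y_b|\psi_b|^2\le C\sum_{b\in\partial U}|\psi_b|^2.$$
Take the hull of $\{|b-a|>j\}$. By (C3), the mass of $\psi$ on live sites beyond distance $j$ drops by a factor $1-cR$ whenever $j$ increases by $R^{-1}+3$. This and (2.1) give the first claim.

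For the second, let $\chi$ be the indicator of the hull of the ball of radius $r/2$ about $a$. Use $G'\chi-\chi G=G'[\chi,K]G$ and its analogue for rows. ∎

For entries with $|a-b|\le r$, this comparison needs the bound in (C1) for only one of the two configurations.

### 2.2 Dirichlet forms

Let $\Lambda$ be a cube or $\mathbb T$; in the latter case we omit the subscript. For real $f$ on $A\cap\Lambda$ define
$$\mathcal E_\Lambda(f)=\tfrac12\sum_{a,b\in A\cap\Lambda}c_{ab}(f_a-f_b)^2=\tfrac12\big|1_\Lambda[f,F]1_\Lambda\big|^2,$$
$$\mathcal R_\Lambda(f)=\min_{u:\Lambda\to\mathbb R}\Big\{R\sum_{a\in A\cap\Lambda}(f_a-u_a)^2+\|\nabla u\|_2^2\Big\},\qquad\|f\|_\Lambda^2=\mathcal E_\Lambda(f)+\mathcal R_\Lambda(f).$$
Since $d\ge3$, the lattice Sobolev inequality gives $\|u-\bar u\|_6\le C\|\nabla u\|_2$, where $\bar u$ is the mean of $u$. Hence
$$f=\text{const}+f'+f'',\qquad R\|f'\|_2^2+\|f''\|_6^2\le C\mathcal R_\Lambda(f). \tag{2.2}$$
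Summing along lattice paths gives, for $l\ge1$,
$$\sum_{|a-b|\le l}(f_a-f_b)^2\le CR^{-1}l^{d+2}\mathcal R_\Lambda(f). \tag{2.3}$$
In particular, the Dirichlet form of a negligible kernel is at most $R^{10}\mathcal R_\Lambda(f)$.

### 2.3 Good configurations

Each live site also carries a number $R_a\in[0,R]$, the variance still hidden there, with $R/2\le\eta+R_a\le2R$. The configuration is *tuned* if $Z_a=z+R_ag_a$ on $A$. Let $\|G\|_{(12)}$ be the largest $\ell^{12}$ norm of a row or column of the array $(|G_{ab}|)$.

A tuned configuration is *good* if it satisfies the following, where $C_0$ is fixed in Section 6.

- **(G1)** $|g_a-m|\le\frac12\operatorname{Im}m$ on $A$.
- **(G2)** $\|G\|_{(12)}\le C_0$ and $|G_{ab}|\le C_0(1+|a-b|)^{-\gamma}$.
- **(G3)** $\|T^+\|\le R^{\alpha-1}$, as an operator on $\ell^2(A)$.
- **(G4)** For some $0\le\theta\le R^{\alpha-1}$ and $\frac12\tau(\operatorname{Im}m)^2\le D\le1$, and all $f$,
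$$\mathcal E(f)\ge\min_{u:\mathbb T\to\mathbb R}\Big\{\sum_{a\in A}\frac{(f_a-u_a)^2}{\pi_a^{-1}+\theta}+D\|\nabla u\|_2^2\Big\}.$$

The right side of (G4) is comparable to $\mathcal R(f)$.

Call a configuration *regular* if $|g_a-m|\le\frac34\operatorname{Im}m$ and (G2) holds with $2C_0$. By (2.1) and interpolation, every row or column $q$ of $T$ then satisfies
$$\|q\|_1\le C/R,\quad\|q\|_6\le C,\quad\|q\|_2^2\le CR^{-4/5},\quad\|q\|_{3/2}\le CR^{-2/3}. \tag{2.4}$$

**Lemma 2.2.** In a good configuration, if $B\subset A$ and $|B|\le CR^{-5/4}$, then $\|RT1_B\|+\|RT^\top1_B\|\le CR^{\alpha/2}$.

*Proof.* Since $L$ is large, (C3) gives $|A|\ge R^{-3/2}$. Sobolev's inequality then implies $\|u\|^2_{\ell^6(A)}\le C\|\nabla u\|_2^2+CR\|u\|^2_{\ell^2(A)}$.

By (2.1), $\sum c_{ab}f_af_b=\sum\pi_af_a^2-\mathcal E(f)$. Insert (G4), expand the square, and use $(\pi_a^{-1}+\theta)^{-1}=\pi_a(1+O(R^\alpha))$. For $f\ge0$ this gives
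$$R\,(f,Tf)\le CR^\alpha\|f\|_2^2+CR\|f\|_{6/5}^2 .$$
Let $f\ge0$ be an $\ell^2$ unit vector supported on $B$, and let $\phi=RTf$. Then $\|\phi\|_2\le C$ and $\|\phi\|_{6/5}\le C\|f\|_{6/5}\le C|B|^{1/3}$. Since $T$ has nonnegative entries,
$$\|\phi\|_2^2=R(\phi,Tf)\le R(\phi+f,T(\phi+f))\le CR^\alpha+CR^{1/6}.$$
The transpose is treated in the same way. ∎

**Lemma 2.3.** In a regular configuration, let $G$ vary at rate $\dot G=RG\zeta G$, where $\zeta$ is a scalar function on $A\cap\Lambda$ with $\|\zeta\|_\infty\le1$. Then $|\dot g_a|\le C$ and $\|\dot G\|_{(12)}\le Cn^{1/4}R^{-1/22}$. The absolute row and column sums of $\dot T$ and $\dot T^+$ are at most $C/R$. With $y$ held fixed, $|\dot{\mathcal E}_\Lambda(f)|\le C\mathcal E_\Lambda(f)$.

*Proof.* The bounds on $\dot g$, $\dot T$ and $\dot T^+$ follow from Cauchy–Schwarz and (2.1). The bound on $\dot{\mathcal E}_\Lambda$ follows from the Leibniz rule for $[f,F(R\zeta/y)F]$ and $\|F\|\le1$.

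On the spaces $\ell^p(A;\mathbb C^n)$, (G2) bounds the $1\to12$ and $12'\to\infty$ norms of $G$ by $C\sqrt n$. Hence the same holds for the $24'\to24$ norm. Interpolating with $\|G\|\le C/R$ gives $\|G\|_{12'\to12}\le C\sqrt nR^{-1/11}$. Since $GG^*\le CR^{-1}\operatorname{Im}G$,
$$\|G\|_{2\to12}\le Cn^{1/4}R^{-1/2-1/22}.$$
Apply this to the $n$ columns of $R\zeta G_{\cdot a}$, and use Minkowski's inequality and $|G_{\cdot a}|\le CR^{-1/2}$. Rows are treated with $G^*$. ∎

**Lemma 2.4 (tuning).** Suppose that (G1)–(G3) hold up to a factor $1+o(1)$ and that $|Z_a-z-R_ag_a|\le2R\epsilon_0$ on $A$. Then the configuration can be tuned by changing each $Z_a$ by at most $CR\epsilon_0$. This changes $g$ by $O(\epsilon_0)$, $G$ by $O(R^{1/220})$ in $\|\cdot\|_{(12)}$, $T^+$ by $O(\epsilon_0/R)$ in norm, and $\mathcal E$ by a factor $1+O(\epsilon_0)$.

*Proof.* We seek a fixed point of $\Phi(\zeta)_a=(z+R_ag_a(Z+R\zeta)-Z_a)/R$. Its derivative at $0$ is $J_{ab}=R_aT^+_{ab}$.

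We have $\|J\|_{\infty\to\infty}\le C$ and $\|J\|\le2R^\alpha$, and $J$ is negligible beyond range $r$. So for the constant $j=\lceil3d/\alpha\rceil$,
$$\|J^j\|_{\infty\to\infty}\le(3jr)^{d/2}(2R^\alpha)^j+o(1)\le\tfrac12.$$
Therefore $\|(1-J)^{-1}\|_{\infty\to\infty}\le C$.

By Lemma 2.3 and continuity, the configuration stays regular on any ball $\|\zeta\|_\infty\le C\epsilon_0$, and there $\|\Phi'-J\|_{\infty\to\infty}=O(\epsilon_0)$. Hence $\zeta\mapsto\zeta+(1-J)^{-1}(\Phi(\zeta)-\zeta)$ is a contraction of such a ball. Integrating Lemma 2.3 gives the remaining claims, since $y$ changes by a factor $1+O(\epsilon_0)$. ∎

## 3. Moves and rounds

A *move* in a cube $Q$ replaces a good configuration by a configuration $(A',K',Z')$ that differs from it only inside $Q$. We require $A'\subset A$, and on $A'$ we require $R'_a\le R_a$ and $Z'_a=z+R_a'g_a$.

Let $\Lambda$ be the $3r$-neighbourhood of $Q$, and put $\delta_a=(1/y'_a-1/y_a)/\rho_a$. The move is *admissible* if the following hold, with all matrices restricted to $A'$.

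- **(M1)** $|g'_a-g_a|\le\epsilon_0$.
- **(M2)** $|G'_{ab}-G_{ab}|\le R^{1/225}$ and $\|G'-G\|_{(12)}\le R^{\alpha/13}$.
- **(M3)** $\|(T^+)'-T^+\|\le5R^{2\alpha-1}$.
- **(M4)** For every $f$ on $A'\cap\Lambda$ there is $h$ on $A\cap\Lambda$, equal to $f$ wherever $\delta_a=0$, with
$$\mathcal E_\Lambda(h)+\sum_{\delta_a>0}\frac{(f_a-h_a)^2}{\delta_a}\le\mathcal E'_\Lambda(f)+R^{2\alpha}\|h\|_\Lambda^2 .$$

A *round* performs simultaneously a family of admissible moves whose cubes $\Lambda$ are at mutual distance at least $r$, and then tunes the result.

**Proposition 3.1.** A round increases $\max|g_a-m|$ and the two best constants in (G2) by at most $R^c$. It increases $\|T^+\|$ and $\theta$ by at most $CR^{2\alpha-1}$, and decreases $D$ by at most $CR^{2\alpha}$.

*Proof.* By Lemma 2.1, each row and column of the new resolvent agrees, up to a negligible error, with the one produced by at most one of the moves. So (M1)–(M3) hold for the joint move up to negligible errors, and Lemma 2.4 applies. Entries with $|a-b|>r$ are negligible, and $R^{1/225}r^\gamma\le R^c$. This proves all the claims except those about (G4).

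Given $f$ on $A'$, patch together the functions $h$ from (M4), with $h=f$ elsewhere. Consider a pair $a,b$ not contained in a single $\Lambda$. Either $c_{ab}$ and $c'_{ab}$ are both negligible, or their difference is negligible and $h=f$ at $a$ and $b$. Summing (M4) and using $\mathcal R(h)\le C\mathcal E(h)$ therefore gives
$$\mathcal E'(f)+R^{9}\mathcal R'(f)\ge(1-CR^{2\alpha})\Big[\mathcal E(h)+\sum\frac{(f_a-h_a)^2}{\delta_a}\Big].$$
Apply (G4) to $h$ and drop the terms with $a\notin A'$. For the others use the series law
$$\frac{(h_a-u_a)^2}{\pi_a^{-1}+\theta}+\frac{(f_a-h_a)^2}{\delta_a}\ge\frac{(f_a-u_a)^2}{\pi_a^{-1}+\delta_a+\theta}.$$
By (M1), $\pi_a^{-1}+\delta_a=1/\pi'_a+O(\epsilon_0/R)$. The resulting minimum over $u$ is comparable to $\mathcal R'(f)$, so it absorbs the term $R^9\mathcal R'(f)$. Tuning costs a further factor $1+O(\epsilon_0)$. ∎

## 4. Adding noise in a cube

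**Lemma 4.1.** Take a good configuration and a cube $Q$ of side $r$ with $R_a=R$ on $Q\cap A$. Let $t_1=R/2$ if $\eta\le R/2$, and $t_1=R$ otherwise. At each $x\in Q\cap A$, add an independent $\mathrm{GUE}(t_1)$ matrix to $K_{xx}$ and put $R'_x=R-t_1$. Then w.o.p. the move is admissible and every added matrix has norm at most $R^{0.45}$.

*Proof.* The norm bound is standard. Realize the added matrices as Brownian motions on $[0,t_1]$, and put $Z_x(t)=Z_x-tg_x(0)$. Below, $x$ always ranges over $Q\cap A$. With $\beta_a=g_a(t)-g_a(0)$, Itô's formula and (1.1) give
$$dG=-G\,dK\,G+G1_Q\beta G\,dt, \tag{4.1}$$
$$dT^\bullet=T^\bullet1_QT^\bullet dt+(\text{martingale})+(\beta\text{-term}),\qquad T^\bullet\in\{T,T^+\}. \tag{4.2}$$
Lemma 2.3 bounds the $\beta$-terms.

If $a$ or $b$ is farther than $r$ from $Q$, Lemma 2.1 shows that the increment and the drifts in entry $(a,b)$ are negligible. Hence so is the martingale part. Only $R^{-C}$ entries therefore need a probabilistic estimate.

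Stop the process when equality first holds in one of (M1)–(M3), or when $\mathcal E_{\Lambda,t}(f)=C_1\|f\|_\Lambda^2$ for some nonconstant $f$. Here $\|\cdot\|_\Lambda$ refers to time $0$, and $C_1$ is chosen in Step 5. Until this time the configuration is regular. We improve each of these bounds w.o.p., which shows that the process does not stop.

**Step 1: traces.** By (1.1) and (2.4), the martingale part of $g_a$ has quadratic variation at most $n^{-1}\int\sum_xT_{ax}T_{xa}\,dt\le Cn^{-1}R^{1/5}$. The drift is at most $C\|\beta\|_\infty/R$. Gronwall's inequality gives
$$\|\beta\|_\infty\prec n^{-1/2}R^{1/10},$$
which improves (M1).

**Step 2: operator norms.** Suppose $w\ge0$ satisfies $\|w\|_1\le e$ and $\|w\|_\infty\le CnRe$. By Hölder's inequality and (2.4),
$$n^{-1}\sum_bw_b(T_{bx}+T_{xb})\le Cn^{-1}\|w\|_{6/5}\le CR^{1/6}e. \tag{4.3}$$
The martingale part of $(Th)_b$ is $-2\operatorname{Re}\sum_x\langle dK_{xx}(GhG^*)_{xb}G_{bx}\rangle$. Since $\|G\|\le C/R$ and $\|G_{b\cdot}\|^2\le Cn/R$, (4.3) applies with
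$$w_b=|(GhG^*)_{xb}|^2,\qquad e=CR^{-2}\sum_aT_{xa}h_a^2.$$
So the quadratic variations, summed over $b$, total at most $CR^{1/6-2}\|h\|_2^2$. The same computation applies to $T^\top$ and $T^+$. Freedman's inequality gives, in operator norm,
$$T^\bullet(t)=T^\bullet(0)+\int_0^tT^\bullet1_QT^\bullet\,du+O_\prec(R^{1/12-1}). \tag{4.4}$$
For $T^+$ the integral has norm at most $4R^{2\alpha-1}$, which improves (M3). For $T$, multiply (4.4) or its transpose by $1_B$ on the right. Gronwall's inequality and $\|T\|\le C/R$ show that the conclusion of Lemma 2.2 holds at all times, for all $B$ simultaneously.

**Step 3: rows and columns.** The martingale part of $G_{ab}$ has quadratic variation $\int\sum_xT_{ax}T_{xb}\,dt$ in the norm $|\cdot|$. By (2.4) this is at most $CR^{1/5}$.

To sum over $b$, let $q=T_{a\cdot}$ and $B=\{q>R^{1/4}\}$. Then $|B|\le CR^{-5/4}$ and $\|q1_{B^c}\|_6\le CR^{1/24}$. Interpolating the bound on $\|RT^\top1_B\|$ with $\|RT^\top\|_{\infty\to\infty}\le C$ gives
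$$\|RT^\top q\|_6\le CR^{\alpha/6}+CR^{1/24}.$$
Thus the martingale part of $G$ is $O_\prec(R^{1/10})$ entrywise and $O_\prec(R^{\alpha/12})$ in $\|\cdot\|_{(12)}$. The $\beta$-term is $O(R^{1/220})$ in both senses. This improves (M2).

**Step 4: the noise in the Dirichlet form.** Define
$$\mathcal B(f,h)=\sum_a\pi_af_ah_a-\sum_{a,b}c_{ab}f_ah_b=\tfrac14\langle fh-f\mathcal Sh\mathcal S^*\rangle,$$
so that $\mathcal B(f,f)=\mathcal E(f)$. We regard $\mathcal B$ as a form on mean-zero functions on $A\cap\Lambda$, extended by zero, with Hilbert norm $\|\cdot\|_\Lambda$. Such functions satisfy $\|f\|_\infty\le R^{-C}\|f\|_\Lambda$ by (2.3). Sites outside $\Lambda$ therefore contribute only negligible errors to the increments below, and we omit these errors.

The derivative of $\mathcal B(f,h)$ when $K_{xx}$ moves in a Hermitian direction $\xi$ is
$$y_x^{-1}\operatorname{Re}\,i\langle\xi(Fh\mathcal S^*fF)_{xx}\rangle.$$
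It vanishes when $f$ or $h$ is constant, because $\mathcal B$ does so for every $K$. Hence it equals $\sum_bj_bf_b$, where $\sum_bj_b=0$ and
$$j_b=y_x^{-1}\operatorname{Re}\,i\langle\xi P_bF_{bx}\rangle,\qquad P_b=(F(h-h_x)\mathcal S^*)_{xb}.$$
By (2.2), the dual norm of $j$ satisfies
$$R\|j\|_*^2\le C\|j\|_2^2+CR\|j\|_{6/5}^2. \tag{4.5}$$

Put $e_x=\sum_bc_{xb}(h_b-h_x)^2$. By unitarity, $\sum_b|P_b|^2=e_x$. By the stopping rule, $\sum_xe_x\le C\|h\|_\Lambda^2$. For $\xi\sim\mathrm{GUE}(1)$, (1.1) gives $\mathbb Ej_b^2\le Cn^{-1}|P_b|^2T_{bx}$. The inequalities of Minkowski and Hölder then give
$$R\,\mathbb E\|j\|_{6/5}^2\le CRe_x\|T_{\cdot x}\|_{3/2}\le CR^{1/3}e_x .$$

For the $\ell^2$ norm, write $P_b=(h_b-h_x)F_{xb}-2i(F(h-h_x)F^*)_{xb}$. Since $\|F_{b\cdot}\|^2\le CnR$, (4.3) shows that the second part contributes at most $CR^{1/6}e_x$. For the first part, split at distance $l=R^{-1/(d+3)}$ and use (G2) and (2.3):
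$$\sum_{x,b}T_{bx}c_{xb}(h_b-h_x)^2\le Cl^{-2\gamma}\sum_xe_x+CRl^{d+2}\mathcal R_\Lambda(h)\le CR^{6\alpha}\|h\|_\Lambda^2.$$

With (4.5) and $t_1\le R$, these bounds give $\int\sum_x\mathbb E\|j\|_*^2\,dt\le CR^{6\alpha}\|h\|_\Lambda^2$. The same argument works with the roles of $f$ and $h$ exchanged. By Freedman's inequality, the martingale part of $\mathcal E_{\Lambda,t}(f)$ is $O_\prec(R^{3\alpha})\|f\|_\Lambda^2$, simultaneously for all $f$ and $t$.

**Step 5: the drift of the Dirichlet form.** Apart from the $\beta$-term, the drift of $c_{ab}$ is
$$\sum_x\frac{c_{ax}c_{xb}}{y_x^2}-\Big(1_Q(a)\frac{\rho_a(0)}{y_a}+1_Q(b)\frac{\rho_b(0)}{y_b}\Big)c_{ab}.$$
Multiply by $\frac12(f_a-f_b)^2$ and sum. In the first term expand
$$(f_a-f_b)^2=(f_a-f_x)^2+(f_b-f_x)^2-2(f_a-f_x)(f_b-f_x).$$
Since $\pi_x/y_x^2=\rho_x(t)/y_x$, the two squares cancel the second term up to $O(\|\beta\|_\infty/R)\mathcal E_{\Lambda,t}(f)$. Therefore
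$$\mathcal E_{\Lambda,t}(f)=\mathcal E_{\Lambda,0}(f)-\int_0^t\sum_x\frac{p_xp'_x}{y_x^2}\,du+(f,N_tf). \tag{4.6}$$
Here $p_x=\sum_{b\in\Lambda}c_{xb}(f_x-f_b)$ and $p'_x=\sum_{b\in\Lambda}c_{bx}(f_x-f_b)$. The matrix $N_t$ is symmetric, and $|(f,N_tf)|\le\epsilon\|f\|_\Lambda^2$ with $\epsilon\prec R^{3\alpha}$.

By Cauchy–Schwarz, the integrand is at most $C\mathcal E_{\Lambda,u}(f)/R$ in absolute value, with $C$ independent of $C_1$. Gronwall's inequality improves the last stopping condition if $C_1$ is large. So w.o.p. the process runs until $t_1$.

**Step 6: proof of (M4).** Let $\mathsf L_t$ be the symmetric matrix of $\mathcal E_{\Lambda,t}$, and let $\tilde{\mathsf L}_t=\mathsf L_t-N_t$. Then $(\mathsf L_tf)_x=(p_x+p'_x)/2$, so $p_xp'_x\le(\mathsf L_tf)_x^2$. Since $\|\phi\|_\Lambda^2\le CR\|\phi\|_2^2$ for all $\phi$,
$$\|\mathsf L_tf\|_2\le C\sqrt R\|f\|_\Lambda,\qquad\|N_tf\|_2\le C\epsilon\sqrt R\|f\|_\Lambda .$$
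Solve $\dot f_t=y^{-2}1_Q\tilde{\mathsf L}_tf_t$ backwards from $f_{t_1}=f$, and put $h=f_0$. We have $\|\dot f_t\|_\Lambda\le C\|f_t\|_\Lambda/R$, so $\|f_t\|_\Lambda\le C\|h\|_\Lambda$. By (4.6),
$$\frac d{dt}(f_t,\tilde{\mathsf L}_tf_t)\ge2\sum_xy_x^2\dot f_x^2-\sum_x\frac{(\mathsf L_tf_t)_x^2}{y_x^2}\ge\sum_xy_x^2\dot f_x^2-\frac{C\epsilon}R\|h\|_\Lambda^2 .$$
Finally, $\int_0^{t_1}y_x^{-2}dt=\delta_x$, so $\int y_x^2\dot f_x^2\,dt\ge(f_x-h_x)^2/\delta_x$. Integration gives (M4). ∎

## 5. Removing a defect

To *kill* a set $B$ means to declare it dead, to set $Z=E$ on $B$, and to set $K=H$ on $B\times B$. The next lemma restores the true operator on a defect $X$, using unrevealed noise on two surrounding layers.

**Lemma 5.1.** There are integers $4\le p<p'<M$, depending only on $d$, with the following property. Let $s$ be a scale, $s'=s^{p'}$ and $R=s^M$. Take a good configuration at scale $R$ and a set $X$ with $|X|\le s^{-13d}$ and diameter at most $30Mr$. Let $U_1,U_2$ be the hulls of the neighbourhoods of $X$ of radii $2$ and $s^{-p}$, and let $\partial_k=\partial U_k$. Assume the following within distance $3r$ of $X$.

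1. Dead clusters have at most $1/s$ sites.
2. Off-diagonal blocks of $H$ and $K$ agree unless both ends lie in $X$.
3. At live sites $a\notin X$ we have $H_{aa}-K_{aa}=W_a+V_a$, where $\|W_a\|\le Cs_a^{0.45}$ and the $V_a\sim\mathrm{GUE}(s_a)$ are independent. Here $s_a=s$ on $\partial_1$, $s_a=s'$ on $\partial_2$, and $s_a=R$ elsewhere. All other data, including $H$ on $X\times X$, are deterministic.

Then there is a deterministic set $B\supset U_2\cup\partial_2$, within distance $2r$ of $X$, such that killing $B$ is w.o.p. an admissible move.

*Proof.* Exponents in expressions $s^{-C}$ will not depend on $M$. Recall that $n\le s^{-100d}$. W.o.p. all $\|V_a\|\le s_a^{0.45}$.

Let $\mathsf A=K-Z$. Let $\mathsf A^k$ be the corresponding matrix after killing $U_k\cup\partial_k$, and let $G^k=(\mathsf A^k)^{-1}$. With $\chi=1_{U_k^c}$, put $Y=\mathsf A^k\chi-\chi\mathsf A$ and $Y'=\chi\mathsf A^k-\mathsf A\chi$. Both are supported on $\partial_k\times\partial_k$ and have norm at most $C$. Moreover,
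$$G^k\chi=\chi\mathsf A^{-1}-G^kY\mathsf A^{-1},\qquad\chi G^k=\mathsf A^{-1}\chi-\mathsf A^{-1}Y'G^k.$$
Combining these identities, on the remaining live sites,
$$G^k=G+G\,(Y'G^kY-\chi Y)\,G. \tag{5.1}$$
So it suffices to control $G^k$ on $\partial_k$. Fix an arbitrarily large integer $j$.

**Step 1: the first layer leaves fewer than $j$ resonances.** Let $\Gamma$ be the restriction of $G^1$ to $\partial_1\times\partial_1$. Its dimension is $\nu=n|\partial_1|\le s^{-C}$. By the Schur complement formula, $\Gamma^{-1}=\operatorname{diag}(v_e)+\Sigma$. The $v_e$ are independent $N(0,s/n)$ variables, $\Sigma$ is independent of them, and $\operatorname{Im}\Sigma\le0$.

Put $\epsilon=s^2\nu^{-2}n^{-1/2}$, and suppose that $\Gamma$ has $j$ singular values at least $1/\epsilon$. Then $(\Gamma^{-1}-i\epsilon)^{-1}$ has $j$ singular values at least $1/(2\epsilon)$. Deleting an index from $\Gamma^{-1}-i\epsilon$ changes its inverse by rank one. So after fewer than $j$ deletions, the inverse $\Gamma'$ satisfies
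$$\operatorname{Tr}\operatorname{Im}\Gamma'\ge\epsilon\|\Gamma'\|^2\ge1/(4\epsilon).$$
We can therefore find indices $e_1,\dots,e_j$ such that, after $e_1,\dots,e_{l-1}$ are deleted, the $e_l$ diagonal entry of the inverse has modulus at least $1/(4\nu\epsilon)$.

The $l$-th condition does not involve $v_{e_1},\dots,v_{e_{l-1}}$, and it confines $v_{e_l}$ to an interval of length $8\nu\epsilon$. Integrate over $v_{e_1},v_{e_2},\dots$ in this order and sum over the indices. The probability is at most $(8\nu^2\epsilon\sqrt{n/s})^j\le s^j$.

Outside this event, (5.1) shows that $G^1$ differs by rank less than $j$ from a matrix $\tilde G=G+G\Xi G$, with $\Xi$ supported on $\partial_1\times\partial_1$ and $\|\Xi\|\le s^{-C}$.

By the pointwise decay in (G2), we can choose $p$ so that $\|\tilde G_{xx}-G_{xx}\|\le s$ for $x\in\partial_2$. On the remaining live sites of $U_2\cup\partial_2$, the matrix $\tilde G$ has norm at most $s^{-C}$, and $\Delta=\mathsf A^2-\mathsf A^1$ has norm at most $C(s')^{0.45}$. Choose $p'$ so that $\|\tilde G(1+\Delta\tilde G)^{-1}-\tilde G\|\le s$ there. The identity
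$$G^2-\tilde G(1+\Delta\tilde G)^{-1}=(1+\tilde G\Delta)^{-1}(G^1-\tilde G)(1+\Delta G^1)^{-1}$$
then gives
$$G^2_{xx}=G_{xx}+O(s)+(\text{rank}<j),\qquad x\in\partial_2. \tag{5.2}$$

**Step 2: the second layer is not resonant.** By (G1), (G2) and the Paley–Zygmund inequality, $\operatorname{Im}G_{xx}$ has at least $cn$ eigenvalues above $c$.

Take distinct basis vectors $e,e'$ located in $\partial_2$. Let $\hat G$ be the inverse of $\mathsf A^2$ with $e,e'$ deleted, and let $w,w'$ be the two deleted columns. Let $\Omega$ be the event that the compressions of $\operatorname{Im}\hat G$ to the blocks of $e$ and of $e'$ each have $j+1$ eigenvalues above $c/2$. For large $n$, (5.2) implies $\Omega$. Moreover, $\Omega$ depends only on $\hat G$.

By the Schur complement formula, minus the imaginary part of $(G^2|_{\{e,e'\}})^{-1}$ is the Gram matrix of
$$(\operatorname{Im}\hat G)^{1/2}w\quad\text{and}\quad(\operatorname{Im}\hat G)^{1/2}w'.$$
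Within their own blocks, $w$ and $w'$ contain independent complex Gaussian vectors with entry variance $s'/n$. These are independent of $\hat G$.

Condition on one of the two displayed vectors and project it out of the other. On $\Omega$, the result is a Gaussian vector whose covariance has $j$ eigenvalues above $cs'/n$. Its squared length is therefore below $ss'/n$ with probability at most $(Cs)^j$. If this happens for neither vector, the Gram matrix is at least $ss'/(2n)$, and so $\|G^2|_{\{e,e'\}}\|\le2n/(ss')$.

Take a union bound over $e,e'$. Since $j$ is arbitrary, $G^2$ has norm at most $s^{-C}$ on $\partial_2$ w.o.p.

**Step 3: killing the nearby sites.** Let $B_3$ be the set of remaining live sites $a$ with $\max_{x\in\partial_2}(|G_{ax}|+|G_{xa}|)>R^{1/36}$. Put $B=U_2\cup\partial_2\cup B_3$. By (G2), $|B|\le s^{-C}R^{-1/3}$. By Lemma 2.1, $B$ lies within $2r$ of $X$. For large $M$, the new dead clusters have at most $C|B|/s\le1/R$ sites, so (C3) persists.

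Killing $B_3$ is a block-diagonal perturbation of norm at most $CR^{0.45}$, and $s^{-C}|B|R^{0.45}\le R^{1/10}$ for large $M$. Expand in a Neumann series and insert (5.1). On the final live set $A'$,
$$\delta G:=G'-G=\sum_{x,x'\in\partial_2\cup B_3}G_{\cdot x}\Xi_{xx'}G_{x'\cdot}.$$
The coefficients from (5.1) itself are supported on $\partial_2\times\partial_2$ and have total norm at most $s^{-C}$. The others have total norm at most $R^{1/10}$.

Put $\omega_x=R^{1/36}$ on $\partial_2$ and $\omega_x=1$ elsewhere. Then $|G_{ax}|+|G_{xa}|\le C\omega_x$ for $a\in A'$, and
$$\sum\|\Xi_{xx'}\|\,\omega_x\omega_{x'}\le s^{-C}R^{1/18},\qquad\sum\|\Xi_{xx'}\|(\omega_x+\omega_{x'})\le s^{-C}R^{1/36}. \tag{5.3}$$
For large $M$ these bounds give (M1) and (M2). They also give $|f\,\delta G|\le s^{-C}R^{1/36-1/2}\|f\|_2$. The change in $\sum f_aT^+_{ab}h_b$ is $\langle f\,\delta G\,hG'\rangle+\langle fGh\,\delta G\rangle$, so (M3) follows from Cauchy–Schwarz and (2.1).

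For (M4), let $h$ be an extension of $f$ to $A\cap\Lambda$ that minimizes $\mathcal E_\Lambda$. Let $\bar h$ be the constant in (2.2) for $h$. By (2.2) and (2.4), for every $x\in A$,
$$R\sum_{a\in A'\cap\Lambda}(T_{ax}+T_{xa})(f_a-\bar h)^2\le C(\omega_x^2+R^{1/3})\|h\|_\Lambda^2\le C\omega_x^2\|h\|_\Lambda^2 . \tag{5.4}$$
Restrict commutators to $A'\cap\Lambda$. Comparing $h$ with the extension of $f$ by the constant $\bar h$ gives
$$\mathcal E_\Lambda(h)\le\tfrac12|[f,F]|^2+CR|B|\,\|h\|_\Lambda^2.$$
By (5.3) and (5.4), $|[f,F'-F]|\le s^{-C}R^{1/36}\|h\|_\Lambda$. Since $\mathcal E'_\Lambda(f)=\frac12|[f,F']|^2$ and $|[f,F]|\le2\|h\|_\Lambda$, (M4) follows. ∎

## 6. The initial configuration

In this section $R=R_0$. Write $H=H^0+\bigoplus_aV_a$, where the $V_a\sim\mathrm{GUE}(R_0)$ and $H^0$ are independent, and $H^0$ has variance profile $S^0=S-R_0$. Take $A=\mathbb T$, $R_a=R_0$ and $Z=z+R_0m$.

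First let $K=H^0$. Since $\|G\|\le C/R$, Gaussian concentration shows that $g_a$, $T_{ab}$ and $T^+_{ab}$ have sub-Gaussian fluctuations of size $CR^{-3}/n$. Gaussian integration by parts gives
$$\mathbb E\big[1+(Z+(S^0g)_a)g_a\big]=0,\qquad\mathbb E\big[(Z+(S^0g)_a)T_{ab}+\bar g_a(1+S^0T)_{ab}\big]=0.$$
The second identity also holds for $T^+$, with $g_a$ in place of $\bar g_a$.

By translation invariance, $\mathbb Eg_a$ solves $1+Zg+(1-R_0)g^2=0$ up to an error $O(R^{-6}n^{-2})$. One root is $m$, and the other has imaginary part at most $-c$. So $\mathbb Eg_a$ is equally close to $m$.

Put $\Theta=(|m|^{-2}-S^0)^{-1}$ and $\Theta^+=(m^{-2}-S^0)^{-1}$. Both have absolute row sums at most $1/R$ and are negligible beyond range $r$. Solving the equations above shows that, for each $a,b$, with probability at least $1-e^{-n^{2/3}}$,
$$|g_a-m|+|T_{ab}-\Theta_{ab}|+|T^+_{ab}-\Theta^+_{ab}|\le n^{-1/2}. \tag{6.1}$$

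**Making the estimate hold everywhere.** Tile $\mathbb T$ by cubes of side $r$. Assign each block of $H^0$ to a cube containing one of its ends. For a cube $Q$, form a matrix by keeping only the blocks assigned to cubes within three steps of $Q$. Let $\Omega_Q$ be the event that this matrix has an off-diagonal block of norm above $3$, or violates (6.1) with $2n^{-1/2}$ for some $a\in Q$ and $|b-a|\le r$. By Lemma 2.1 and the remark after it, $\mathbb P(\Omega_Q)\le e^{-\sqrt n}$.

Colour the cubes periodically with $k=16^d$ colours. Each $\Omega_Q$ depends on at most one cube of each colour. Let $\varpi=e^{-n^{1/3}}$. We fix the blocks one colour at a time, so that after $i$ colours every $\Omega_Q$ has conditional probability at most $\varpi^{k+1-i}$.

By Markov's inequality, the true blocks of a cube violate this requirement with conditional probability at most $7^d\varpi$. When they do, substitute values that satisfy it, and *mark* the cube and its neighbours. At the end no $\Omega_Q$ occurs. By Lemma 2.1, the resulting matrix $K$ satisfies (C1), and satisfies (6.1) with $3n^{-1/2}$ everywhere.

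**Verification of (G1)–(G4).** Condition (G1) is clear. The random walk estimate $\Theta_{ab}\le C(1+|a-b|)^{2-d}$ gives (G2) with some constant, and we let $C_0$ be twice that constant. Since $|m^{-2}|\ge1$, $|m^{-2}-1|\ge c$ and $\sigma(S)\subset[1-4d\tau,1]$, we have $\|\Theta^+\|\le C$. Hence $\|T^+\|\le C$.

For (G4), put $\rho=\operatorname{Im}m$, $y=\operatorname{Im}Z$ and $\mu=y/\rho$, so that $\Theta=(\mu+1-S)^{-1}$. On a Fourier mode where $1-S$ equals $\lambda$, the Dirichlet form of $y^2\Theta$ has symbol
$$y^2\Big(\frac1\mu-\frac1{\mu+\lambda}\Big)=\Big(\frac1{y\rho}+\frac1{\rho^2\lambda}\Big)^{-1}.$$
This form is exactly $\min_u\{y\rho\|f-u\|_2^2+\tau\rho^2\|\nabla u\|_2^2\}$. By (2.3), the error from (6.1) is at most $Cn^{-1/2}r^{d+2}\mathcal R(f)\le n^{-0.4}\mathcal R(f)$.

Now tune by Lemma 2.4. The result is a good configuration with room to spare. It has $|g_a-m|=o(1)$, it satisfies (G2) with $C_0/2+o(1)$, and it has $\|T^+\|,\theta\le R^{2\alpha-1}$ and $D=\tau\rho^2-o(1)$.

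The increments in Proposition 3.1 form geometric series over dyadic scales. Therefore:

> **(∗)** For large $n$, every sequence of rounds starting from this configuration, with a bounded number of rounds at each scale, produces only good configurations.

## 7. Induction over scales

Let $R_*$ be the scale in $[\eta,2\eta)$.

**Proposition 7.1.** One can couple $H$ with a random good configuration at scale $R_*$ that has $R_a=0$ on $A$ and satisfies
$$\mathbb E|A^c|\le R_0|\mathbb T|,\qquad\mathbb E\operatorname{rank}(K-H)\le\eta^5n|\mathbb T| .$$

*Proof.* Split $H_{aa}-H^0_{aa}$ into independent increments $V_a^R$, indexed by the scales $R_*\le R\le R_0$. They have variance $R/2$ for $R>R_*$, and variance $R_*$ at the last scale. The sum of the increments at scales at most $R$ is $\mathrm{GUE}(R)$. We call it the *tail at scale $R$*.

Take $M$ from Lemma 5.1. Put $s_0=R_0$, $s_{i+1}=s_i^M$, $r_i=s_i^{-4}$ and $q=20dM$. For each $s_i\ge R_*$ we construct a good configuration at scale $s_i$ with $R_a=s_i$, and a union $X_i$ of *marked* cubes from the tiling of side $r_i$. They will have two properties.

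- **(H1)** Off-diagonal blocks of $K$ and $H$ agree unless both ends lie in $X_i$. At live sites $a\notin X_i$, the difference $H_{aa}-K_{aa}$ is the tail at scale $s_i$, and its increments have not been revealed.
- **(H2)** Any $k$ given cubes at mutual distance at least $r_i^3$ are all marked with probability at most $s_i^{qk}$.

Section 6 gives the case $i=0$. Given stage $i$, write $s=s_i$ and reveal $H$ on $X_i$. Define $\partial_1,\partial_2$ from $X_i$ as in Lemma 5.1.

**Lowering the scale.** For $R=s,s/2,\dots,2s_{i+1}$, tile $\mathbb T$ by cubes of side $R^{-4}$ and colour them periodically with $16^d$ colours. For each colour perform one round of the moves in Lemma 4.1.

The increments we propose are the true $V_a^R$, with two exceptions. We use independent copies on $X_i\cup\partial_1$ at all scales, and on $\partial_2$ at scales at most $s^{p'}$.

Each proposal in a cube is a *trial*. It *fails* if the conclusion of Lemma 4.1 is false. In that case we substitute increments for which the conclusion is true.

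**Removing the old defects.** Now let $R=s_{i+1}$ and $r=r_{i+1}$. Split $X_i$ into *groups* by joining marked cubes at distance at most $10r$. A marked cube is *crowded* if, within distance $r^2$ of it, there are $2M$ marked cubes at mutual distance at least $r_i^3$.

If a marked cube is not crowded, the marked cubes within $r^2$ of it are covered by fewer than $2M$ balls of radius $3r_i^3$. Its group then has at most $s^{-13d}$ sites and diameter at most $30Mr$. Also, fewer than $2M$ groups lie within $r^2/2$ of that group.

Consider the groups that contain an uncrowded cube and have no failed trial within distance $10r$. Each satisfies the hypotheses of Lemma 5.1, conditionally on everything revealed so far, since the true tails on $\partial_1$ and $\partial_2$ have not been used. Divide these groups into $2M$ classes, each separated by $r^2/2$, and use one round per class.

For each group, reveal $H$ on the set $B$ of Lemma 5.1, and kill $B$ if that move is admissible. This is again a trial, and it fails if the move is not admissible. The sets $B$ of different groups are far apart, so these trials do not affect each other's hypotheses.

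Finally, mark every cube of side $r$ that meets the cube of a failed noise trial, or lies within $2r$ of a group that was not killed. By (∗) the configuration is good, and (H1) holds by construction.

**Proof of (H2).** Each newly marked cube has, within distance $2r^2$, a witness of one of two kinds.

- *A failed trial.* There are at most $R^{-10d}$ possible locations and rounds. By Lemmas 4.1 and 5.1, for large $n$ each trial fails with conditional probability at most $R^{q+11d}$, given all earlier information.
- *A family of $2M$ old marked cubes at mutual distance at least $r_i^3$.* There are at most $R^{-18dM}$ such families. The inductive bound for each is $s^{2Mq}=R^{40dM}$.

For $k$ new cubes at mutual distance at least $r^3$, the witnesses are distinct, and all the old cubes among them are $r_i^3$-separated. The bounds therefore multiply. The total is at most $(R^{q+d}+R^{22dM})^k\le R^{qk}$.

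**The last stage.** Let $i$ be the last index with $s_i\ge R_*$. Lower the scale as above through $R_*$, using independent copies only on $X_i$, and remove no defects. The moves at scale $R_*$ set $R_a=0$.

Now $K-H$ is supported on $X_i$ and the cubes of failed trials. A given site belongs to this set with probability at most $2s_i^q\le\eta^5$, because $s_i^M<2\eta$. A site killed at stage $l+1$ lies within $2r_{l+1}$ of $X_l$. This has probability at most $(5r_{l+1})^ds_l^q\le s_{l+1}$, and these numbers sum to at most $R_0$. ∎

## 8. Proof of the Theorem

### 8.1 Part (ii)

Take the configuration of Proposition 7.1. Its resolvent is $G=1_AG^A1_A$, where $G^A=(K-E-i\eta1_A)^{-1}$. Put $\hat G=(K-z)^{-1}$. Then $\operatorname{rank}(\hat G-\mathcal G)\le\operatorname{rank}(K-H)$, and
$$G^A1_A=\hat G(1_A-iY),\qquad1_AG^A=(1_A-iY')\hat G, \tag{8.1}$$
where $Y=\eta1_{A^c}G^A1_A$ and $Y'=\eta1_AG^A1_{A^c}$.

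We have no bound on $G^A$ at dead sites. However, the Wegner estimate shows that $Y$ has few large singular values. Fix a large constant $t$. Let $\Pi$ be the spectral projection of $Y^*Y$ onto $[0,t^2]$ in $\ell^2(A;\mathbb C^n)$. If $v$ is in the range of $1_A-\Pi$ and $\phi=G^Av$, then
$$\|(K-E)\phi\|=\|v+i\eta Gv\|\le2\|v\|\le(2\eta/t)\|\phi\|.$$
By the min–max principle, the Wegner estimate and Proposition 7.1,
$$\mathbb E\operatorname{rank}(1_A-\Pi)\le(C\eta/t+\eta^5)\,n|\mathbb T|. \tag{8.2}$$
The same bound holds for the corresponding projection $\Pi'$ of $Y'Y'^*$.

**The first inequality.** We have $\operatorname{Im}G=\eta GG^*$. By (8.1), $\eta G\Pi G^*\le(1+t^2)1_A(\operatorname{Im}\hat G)1_A$. Hence for $a\in A$,
$$c\le\rho_a\le(1+t^2)\operatorname{Im}\langle\mathcal G_{aa}\rangle+w_a,$$
where $w_a\ge0$ and, by (8.2), $\mathbb E\sum_aw_a\le C(t^{-1}+t^2\eta^4)|\mathbb T|$.

Take $t$ large and then $n$ large. By Markov's inequality, the expected fraction of sites with $\operatorname{Im}\langle\mathcal G_{aa}\rangle\ge c'$ is at least $1/2$. Translation invariance of $H$ gives the first inequality on the torus.

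**The second inequality.** Let $f_a=\cos(ka_1)$, with $k\in(2\pi/L)\mathbb Z$ and $\sqrt\eta\le k\le2\sqrt\eta$. The minimizer in $\mathcal R(f)$ may be truncated to $[-1,1]$. Adding the dead sites to the sum and using the Fourier transform gives $\mathcal R(f)\ge c\eta|\mathbb T|-8\eta|A^c|$. So by (G4),
$$\mathbb E|[f,\eta G]|^2\ge c\eta|\mathbb T|.$$
The identity $[f,G^A]=-G^A[f,K]G^A$ and (8.1) give
$$\Pi'[f,G]\Pi=\Pi'(1_A-iY')[f,\hat G](1_A-iY)\Pi .$$
The operators $\eta G$, $\eta\hat G$ and $\eta\mathcal G$ are contractions. The rank bounds therefore imply
$$c\eta|\mathbb T|\le Ct^4\,\mathbb E|[f,\eta\mathcal G]|^2+C(\eta/t+t^4\eta^5)|\mathbb T|.$$
Again take $t$ large and then $n$ large. Since $(f_a-f_b)^2\le4\min(1,\eta|a-b|^2)$, we obtain
$$\eta\sum_b\min(1,\eta|b|^2)\,\mathbb E|\mathcal G_{0b}|^2\ge c .$$
By Ward's identity and the Wegner estimate, $\eta\sum_b\mathbb E|\mathcal G_{0b}|^2=\mathbb E\operatorname{Im}\langle\mathcal G_{00}\rangle\le C$. The second inequality on the torus follows.

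By Ward's identity, both inequalities involve only finitely many entries of $\mathcal G$. They pass to $\mathbb Z^d$ by strong resolvent convergence as $L\to\infty$. This proves (ii).

### 8.2 Part (i)

The passage from boundary positivity to purity follows [JL00]. We include it because our hopping is unbounded.

For almost every $E\in I$, the boundary values of $\mathcal G$ exist almost surely. By (ii) and ergodicity, almost surely some basis vector $e'$ has $\operatorname{Im}\mathcal G_{e'e'}(E+i0)>0$.

Let $e\ne e'$ be basis vectors. Put $v=H_{e'e'}$, and let $\mathcal G^0$ be the resolvent with $v$ set to zero. Then
$$\mathcal G_{e'e'}=\frac{\mathcal G^0_{e'e'}}{1+v\mathcal G^0_{e'e'}},\qquad\mathcal G_{ee}=\mathcal G^0_{ee}-\frac{v\,\mathcal G^0_{ee'}\mathcal G^0_{e'e}}{1+v\mathcal G^0_{e'e'}}.$$
If $l$ is the graph distance from $e$ to $e'$, then $(H^l)_{ee'}$ is a nonzero polynomial in the off-diagonal entries. So almost surely $\mathcal G^0_{ee'}$ and $\mathcal G^0_{e'e}$ are not identically zero. By the Luzin–Privalov theorem, their boundary values are nonzero almost everywhere.

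If $\mathcal G_{e'e'}(E+i0)$ is not real, neither is $\mathcal G^0_{e'e'}(E+i0)$. Then $v\mapsto\mathcal G_{ee}(E+i0)$ maps $\mathbb R$ injectively into a circle in the closed upper half-plane. It is real for at most one value of $v$. By Fubini's theorem, almost surely
$$0<\operatorname{Im}\mathcal G_{ee}(E+i0)<\infty\quad\text{for every $e$ and almost every }E\in I.$$

It remains to exclude singular spectrum. Now let $\mathcal G^0$ be the resolvent with $H_{ee}$ set to zero, and let $\mu_e$ be the spectral measure of $e$. The singular part of $\mu_e$ is carried by the energies where $\operatorname{Im}\mathcal G_{ee}(E+i0)=\infty$. At such energies $\mathcal G^0_{ee}$ has no finite nonreal boundary value. The energies in $I$ with that property form a Lebesgue null set that does not depend on $H_{ee}$. By rank-one spectral averaging, $\int\mu_e(\cdot)\,dH_{ee}$ is Lebesgue measure, so this set almost surely has $\mu_e$-measure zero. This proves (i). ∎
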